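\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem*{question}{Question}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Rn}{\mathcal{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}

\title[Hyperbolicity and ellipticity of renormalisation]{Hyperbolicity and ellipticity of renormalisation for circle maps with several breaks}
\author{Claude}
\date{Autonomous unpublished manuscript}

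\begin{document}

\begin{abstract}
This article is concerned with generalised interval exchange transformations whose total non-linearity does not vanish. We work in genus one, where they are circle diffeomorphisms with $k$ breaks. We prove that renormalisation is uniformly hyperbolic, with $k$ unstable directions, for all combinatorics of bounded type and for breaks of arbitrary size, provided that exactly one break has the sign of the total non-linearity. Global $\mathcal{C}^{1+\delta}$-rigidity follows. We then show that hyperbolicity is false in general: for two equal breaks and a quadratic rotation number we exhibit an elliptic periodic point. For a suitable size of the breaks it carries an island of stability. This produces an open set of smooth maps in which all the maps with that rotation number give the same invariant measure to the arc between the breaks.
\end{abstract}

\maketitle

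\section{Introduction}

Rigidity theorems in one-dimensional dynamics are usually explained by one picture. A renormalisation operator acts on a space of maps and its recurrent set is hyperbolic. The unstable directions account for the combinatorial invariants, and the stable manifolds are the smooth conjugacy classes.

For generalised interval exchange transformations (GIETs), Ghazouani \cite{Gh} established this picture at standard exchanges of periodic type with hyperbolic matrix, among maps whose total non-linearity vanishes. The last assumption keeps the problem close to a linear one: the fixed point is a piecewise isometry, and its multipliers are read off an integer matrix. The total non-linearity is invariant under renormalisation. When it is not zero, the limits of renormalisation are piecewise Moebius maps which can be very far from isometries.

\begin{question}
Is the renormalisation of GIETs hyperbolic when the total non-linearity does not vanish?
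\end{question}

We study this question in genus one, for any number of intervals. The answer is positive under a sign condition, with no assumption on the size of the non-linearity. It is negative in general.

\vspace{2mm}
\paragraph*{\bf Main results}
A \emph{circle diffeomorphism with breaks} is an orientation preserving homeomorphism $f$ of $\mathbb{R}/\mathbb{Z}$ with $k$ marked points $b_0=0,b_1,\dots,b_{k-1}$, which is a $\mathcal{C}^{2+\nu}$-diffeomorphism, $\nu>0$, on each closed arc between them. The \emph{sizes} of the breaks are the numbers
$$\sigma_i=\log \D f(b_i^-)-\log \D f(b_i^+)\neq0 .$$
Their sum $\sigma$ is the total non-linearity $\int\eta_f$, where $\eta_f=\D\log\D f$. If the rotation number $\alpha$ is irrational, the \emph{combinatorics} of $f$ consists of $\alpha$ and of the numbers $\beta_i=\mu[b_0,b_i]$, where $\mu$ is the invariant probability measure. It is of \emph{type $M$} if
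$$\|j\alpha\|\geq \frac1{M|j|}\quad(j\neq0),\qquad \|j\alpha+\beta_i-\beta_l\|\geq\frac1{M(1+|j|)}\quad(j\in\mathbb{Z},\ i\neq l),$$
where $\|\cdot\|$ is the distance to $\mathbb{Z}$. It is of \emph{bounded type} if this holds for some $M$. The renormalisations $\Rn^nf$ approach a $2k$-dimensional manifold $\E$ of piecewise Moebius maps, which depends only on the sizes (see Section \ref{defs}).

\begin{thm}\label{main}
Assume that $\sigma\neq0$ and that $\sigma_0$ is the only size which has the sign of $\sigma$.
\begin{enumerate}
\item If $f$ is of bounded type, its renormalisations accumulate on a compact set of complete orbits of $\Rn$ in $\E$. This set is uniformly hyperbolic, with $k$ stable and $k$ unstable directions, and an orbit in it is determined by its itinerary.
\item If $f$ and $\wt f$ have the same sizes and the same combinatorics of bounded type, then $\dist(\Rn^nf,\Rn^n\wt f)$ decays exponentially, and $f$ and $\wt f$ are $\mathcal{C}^{1+\delta}$-conjugate for some $\delta>0$.
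\end{enumerate}
\end{thm}

The number $k$ is the codimension $(d-1)+(g-1)$ of \cite{MMY,Gh}, for $d=k+1$ intervals and genus $g=1$. Some condition on the sizes is necessary, as the next result shows.

\begin{thm}\label{elliptic}
Let $g$ be a circle diffeomorphism with one break, of size $s>0$, and with rotation number $(\sqrt5-1)/2$. Let $f_0$ be its lift to the double cover with rotation number $\alpha=(\sqrt5-1)/4$. It has two breaks of size $s$, and its renormalisations converge to a periodic orbit of $\Rn$.
\begin{enumerate}
\item If $11+8\sqrt2<\cosh s<31$, this orbit has two non-real multipliers of modulus one.
\item For some $s$ in this range, and for every such $g$, there is a neighbourhood of $f_0$, among maps with two breaks of size $s$, in which every map of rotation number $\alpha$ satisfies $\mu[b_0,b_1]=1/2$.
\end{enumerate}
\end{thm}

In this neighbourhood the break points may be moved freely, and no symmetry is imposed. The topological class of $f_0$ is therefore locally defined by one condition instead of the expected two: the second combinatorial invariant is locked.

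We make no claim about unbounded type. For sizes not covered by Theorem \ref{main} we treat only the example above, and in higher genus we obtain only the negative statement of Remark \ref{genus}.

\vspace{2mm}
\paragraph*{\bf Previous work}
The study of maps with one break goes back to Khanin and Vul \cite{KV}. Hyperbolicity and rigidity in that case are due to Khanin, Khmelev, Teplinsky, Koci\'c and Mazzeo \cite{KKh,KT,KK,KKM}. For several breaks and $\sigma=0$ the renormalisations become affine, and rigidity was proved by Cunha and Smania \cite{CS} and by Berk and Trujillo \cite{BT}. For $\sigma=0$ in higher genus, see \cite{MMY,Gh,GU}.

For several breaks and arbitrary $\sigma$, Ghazouani and Khanin \cite{GK} identified $\E$ with an open set of a character variety and showed that $\Rn$ is symplectic. Teplinsky \cite{Te} constructed a time-reversing duality, as a step towards hyperbolicity. The work closest to Theorem \ref{main} is that of Goncharuk, Gorbovickis and Yampolsky \cite{GGY1,GGY2}, who obtain hyperbolicity for bounded type and \emph{small} breaks. Theorem \ref{main} removes the smallness assumption under the sign condition, and Theorem \ref{elliptic} shows that it cannot be removed altogether.

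Extra unstable directions were found for Lorenz maps by Martens and Winckler \cite{MW}. Elliptic points of mapping classes, and the use of KAM theory to study them, are familiar on compact character varieties \cite{Br,FGLM}.

\vspace{2mm}
\paragraph*{\bf Strategy of the proof}
\begin{enumerate}
\item Under the sign condition, the limits of renormalisation are convex in a strong sense (Section \ref{convex}).
\item We compare two convex orbits through the relative entropy of the ways in which their branches are composed. Along an orbit segment, these entropies add up to boundary terms plus an interaction of indefinite sign. Convexity lets us absorb the interaction exactly (Section \ref{entropy}).
\item The non-negative remainder controls the distance between the two orbits. This gives hyperbolicity, in the spirit of Lewowicz's Lyapunov functions \cite{Le}, and then rigidity (Sections \ref{hyp} and \ref{rigidity}).
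\item The multipliers in Theorem \ref{elliptic} are computed in cross-ratio coordinates (Section \ref{ell}). Locking follows from Moser's theorem on the centre manifold (Section \ref{lock}).
\end{enumerate}
The second step was suggested by the de Sitter tori of Mion-Mouton \cite{MM}, and by the link between entropy, inversions and the Liouville equation in the Mallows model \cite{St}. No result from these two works is used.

\section{Circle diffeomorphisms with breaks}\label{defs}

\subsection{Pairs and renormalisation}
A \emph{pair} $T=(T_-,T_+)$ consists of two increasing homeomorphisms, its \emph{branches},
$$T_-:I_-=[-l_-,0]\to[m,l_+],\qquad T_+:I_+=[0,l_+]\to[-l_-,m].$$
They are smooth apart from $k-1$ interior breaks $y_1,\dots,y_{k-1}$ of sizes $\sigma_1,\dots,\sigma_{k-1}$, and their total non-linearity is $\sigma$. The $y_i$ and $y_0=0$ cut $I=I_-\cup I_+$ into $k+1$ \emph{pieces}. Gluing the ends of $I$ gives a circle homeomorphism, so a pair has a combinatorics. Cutting the circle at $f(0)$ turns $f$ into a pair.

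A \emph{step} replaces $T$ by a first return map.
\begin{itemize}
\item If $m<0$ the step is \emph{positive}: $I_-$ is cut down to $[m,0]$ and $T_+$ is replaced by $T_-\circ T_+$.
\item If $m>0$ the step is \emph{negative}: $I_+$ is cut down to $[0,m]$ and $T_-$ is replaced by $T_+\circ T_-$.
\end{itemize}
In the new composition, the branch applied first is called \emph{lower} and the other one \emph{upper}. The operator $\Rn$ is one step followed by a linear rescaling to $|I|=1$. The \emph{itinerary} records the signs of the steps, the breaks which lie in the removed interval, and the order of the $y_i$ at each stage. For bounded type, the itinerary and the combinatorics determine each other.

The distance $\dist$ between two pairs is the distance between the endpoints of corresponding pieces and of their images, plus the $\mathcal{C}^1$-distance between the affinely normalised restrictions to the pieces.

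\subsection{Denjoy theory}
We use the following classical facts, valid when $\log\D f$ has variation at most $V$ and $\alpha$ is irrational \cite[Chapters VI and VII]{He}. One has $|\log\D f^{q_n}|\leq V$ at the denominators $q_n$ of $\alpha$. Distortion along disjoint iterates is at most $e^V$. The atoms of the dynamical partitions shrink exponentially, and Lebesgue measure is ergodic.

For type $M$ the geometry is bounded. In particular, for a pair, the points $T^j(y_i)$ with $0\leq i<k$ and $|j|\leq J$ are separated by a distance depending only on $M,V,J$. If $f$ is of bounded type, all the $\Rn^nf$ are of one type $M$, since the return times to the $n$-th interval are comparable to the inverse of its $\mu$-measure.

\subsection{Moebius pairs}
Let $\E$ be the set of normalised pairs which are Moebius on each piece and whose germs at $0^-$ and $0^+$ satisfy, as Moebius maps,
\begin{equation}\label{comm}
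T_+\circ T_-(x)=T_-\circ T_+(e^{\sigma_0}x).
\end{equation}

\begin{thm}[Ghazouani--Khanin \cite{GK}]\label{GKthm}\leavevmode
\begin{enumerate}
\item $\E$ is a manifold of dimension $2k$. Holonomy identifies it locally with the relative $\mathrm{PSL}(2,\mathbb{R})$-character variety of the $k$-holed torus, and $\Rn$ with a change of marking determined by the itinerary. In particular $\Rn$ is an analytic local diffeomorphism and preserves a symplectic form.
\item Suppose that the pieces of $\Rn^nf$ have length at least $\ell>0$ for $n\leq N$. There are $K>0$, $\lambda<1$ and $P_n\in\E$ such that, for $n\leq N$ larger than a constant,
$$\dist(\Rn^nf,P_n)+\dist(\Rn P_{n-1},P_n)\leq K\lambda^n .$$
\end{enumerate}
\end{thm}

In \cite{GK} this is phrased for Rauzy induction, which amounts to another choice of section. The constants come from the cross-ratio distortion estimate, and depend only on $\ell$ and on $\mathcal{C}^{2+\nu}$-bounds for $f$. The bound on the second term follows from the bound on the first, because a step is Lipschitz for $\dist$ on $\mathcal{C}^2$-bounded pairs.

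\section{Convex pairs}\label{convex}

Until the end of Section \ref{rigidity} we make the assumption of Theorem \ref{main}. After conjugating by $x\mapsto-x$ if necessary, \textbf{we assume that $\sigma>0$ and that $\sigma_i<0$ for $i\geq1$.}

The \emph{weight} of an increasing piecewise Moebius map $T$ is $W=\eta_T/2$. The integral of $W$ over an interval is the \emph{mass} of that interval. Away from the breaks,
\begin{equation}\label{ode}
\D\log\D T=2W,\qquad \D W=W^2 .
\end{equation}

\begin{definition}
Such a map is \emph{convex} if $W\geq0$ and every break $y$ has a negative size $-\kappa$ and satisfies
\begin{equation}\label{jump}
W(y^-)\leq W(y^+)\leq e^{\kappa}\,W(y^-).
\end{equation}
A pair is convex if both its branches are.
\end{definition}

\begin{lemma}\label{compose}
Let $T_1,T_2$ be convex, and put $B=W_1$ and $C=(W_2\circ T_1)\,\D T_1$. Then $T_2\circ T_1$ is convex, with weight $B+C$. If $B,C>0$, then
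\begin{equation}\label{stack}
\D\log(C/B)=B+C \ \text{ away from the breaks, and }\ (C/B)(y^+)\geq (C/B)(y^-)\ \text{ at each break } y.
\end{equation}
The last inequality is strict if the inequalities \eqref{jump} are strict at that break.
\end{lemma}

\begin{proof}
By \eqref{ode}, $\D\log B=B$ and $\D\log C=2B+C$. At a break of $T_1$, the function $C$ is multiplied by $e^\kappa$ and $B$ by a factor in $[1,e^\kappa]$. At a break of $T_2$, the function $B$ is continuous and $C$ is multiplied by a factor in $[1,e^\kappa]$.
\end{proof}

Let $\K_M$ be the set of orbits $(P_n)_{n\in\mathbb{Z}}$ of $\Rn$ in $\E$ such that every $P_n$ is convex, is of type $M$, and satisfies $|\log\D P_n|\leq M$. By bounded geometry, $\K_M$ is compact for the product topology.

\begin{lemma}\label{strict}
There is $L_0$ such that, along any orbit in $\K_M$, any $L_0$ consecutive steps include both signs, and each break belongs during these steps at least once to the lower branch and at least once to the upper branch of the composition. The weights are positive and the inequalities \eqref{jump} are strict, uniformly on $\K_M$.
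\end{lemma}

\begin{proof}
Both signs occur because the partial quotients are bounded. If $y_i$ is never in the upper branch during $L$ steps, it remains in the interval obtained after these steps. If it is never in the lower branch, then $T(y_i)$ remains in that interval. For large $L$, both cases contradict type $M$.

By \eqref{ode} and \eqref{jump}, the weight of a convex branch is either positive or identically zero. The total mass is $\sigma/2>0$, so at each stage one branch has positive weight. Both branches of $P_n$ involve both branches of $P_{n-L_0}$, so both weights are positive.

By the proof of Lemma \ref{compose}, the first inequality in \eqref{jump} becomes strict when the break is in the lower branch, and the second when it is in the upper branch. They stay strict afterwards. Uniformity follows from compactness.
\end{proof}

\begin{proposition}\label{limits}
Let $f$ be of bounded type. There is $M$ such that any sequence $n_j\to\infty$ has a subsequence along which $(\Rn^{n_j+i}f)_{i\in\mathbb{Z}}$ converges to an element of $\K_M$.
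\end{proposition}

\begin{proof}
By Section \ref{defs}, only convexity needs proof. By Lemma \ref{compose} it is enough to consider the stages at which the branches are of the form $f^q$ with $q=q_n$. Put $w(x)=\sum_{j<q}\D f^j(x)$. We claim that the probability measures
$$\frac1{w(x)}\sum_{j<q}\D f^j(x)\,\delta_{f^j(x)}$$
converge weakly to Lebesgue measure, uniformly in $x$.

Let $J$ be the short arc from $f^{-q_{n-1}}(x)$ to $f^{q_{n-1}}(x)$. The arcs $f^j(J)$, $j<q$, cover the circle with bounded multiplicity, and by bounded distortion their lengths are comparable to $\D f^j(x)/w(x)$. Hence $w\to\infty$, and any weak limit has a bounded density $\varrho$. Shifting the index $j$ gives $\int(\psi\circ f)\,\D f\,\varrho=\int\psi\varrho$ for continuous $\psi$. So $\varrho$ is $f$-invariant, and $\varrho=1$ by ergodicity.

It follows that $\eta_{f^q}=\sum_{j<q}(\eta_f\circ f^j)\,\D f^j=(\sigma+o(1))\,w$. After rescaling, the functions $\sigma w/2$ are uniformly bounded and Lipschitz on the pieces, so they converge to the weight of the limit. They are positive and they satisfy \eqref{jump}, because crossing a break multiplies some of the terms of $w$ by $e^\kappa$ and leaves the others unchanged.
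\end{proof}

\section{An entropy identity}\label{entropy}

Let $(P_n)\in\K_M$, and let $N<N'$ be such that step $N'$ is positive. Let $(\wt P_n)$ be a second orbit segment in $\E$, with the same itinerary from $N$ to $N'$. We assume that it is either part of an element of $\K_M$, or a sufficiently small perturbation of $(P_n)$. In this section and the next, the constants $K$ and those implied by $O(\cdot)$ depend only on $M$ and on the sizes. We do not rescale, so that $I^{n+1}\subset I^n$.

\subsection{Comparing two orbits}
Let $h:I^{N'}\to\wt I^{N'}$ be the homeomorphism which maps each piece onto the corresponding one, multiplying mass by a constant on each piece. Extend $h$ to $I^N$, one step at a time, by requiring that it conjugate the lower branches of that step. Then $h$ is piecewise smooth and matches the breaks at every stage.

At stage $n$, define on each of the intervals $I_\pm$
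$$v=\log\frac{\wt W\circ h}{W},\qquad \varphi=\log\frac{\D\wt T\circ h}{\D T},\qquad F(x)=\int^x\big((\wt W\circ h)\,\D h-W\big),$$
where the integral starts at the left end of that interval. Let $c_\pm$ be the value of $\varphi$ at the left end of $I_\pm$. By \eqref{ode}, and because the sizes agree,
\begin{equation}\label{rel}
\varphi=c_\pm+2F\ \text{ on }I_\pm,\qquad u:=v-F\ \text{ is constant on each piece.}
\end{equation}
The two total masses are equal. So $F$ takes opposite values, $d$ and $-d$, at the right ends of $I_+$ and $I_-$. Put
$$S_n=|c_+|+|c_-|+|d|+\max_{i\geq1}|F(y_i)|+\operatorname{osc}_Iu .$$
A normalised pair can be recovered, smoothly, from the masses of its pieces, the ratios of the values of $W$ at their left ends, and the derivatives at the left ends of $I_\pm$. Hence $S_n$ is comparable to $\dist(P_n,\wt P_n)$. Finally, let
$$\Psi_n=\int_{I}v\,dF=\int_Iu\,dF+d^2,\qquad \Xi_n=c_-d-2d^2-\tfrac12c_+c_- .$$
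Since $\int_I dF=0$, we have $\Psi_n+\Xi_n=O(S_n^2)$.

\subsection{The entropy of a step}
Consider step $n$, and mark with a prime the quantities at stage $n+1$. Let $T_B$ be the lower branch. On its domain, let $B$ and $C$ be as in Lemma \ref{compose}, and let $U=B+C$. Let $\wt B,\wt C,\wt U$ be the corresponding functions for $\wt P_n$, pulled back by $h$ as densities. The subscripts $B$ and $U$ on $F,u,v,\varphi$ refer to this domain before and after the step.

Put $F_C=F_U-F_B$ and $G=F\circ T_B$. Then $G=F_C$ in a positive step, and $G=d'+F_C$ in a negative step. Let $p=C/U$ and $\wt p=\wt C/\wt U$. For a function $q$ with values in $(0,1)$, define the relative entropy
\begin{equation}\label{pinsker}
H(q)=\int\Big(\wt B\log\frac{1-\wt p}{1-q}+\wt C\log\frac{\wt p}{q}\Big)\ \geq\ 2\int(\wt p-q)^2\,\wt U .
\end{equation}
The inequality is Pinsker's. A star will denote any quantity obtained by exchanging the roles of the two orbits.

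\begin{lemma}\label{step}
Let $c=c_-$ in a positive step and $c=c_+$ in a negative step. Then
$$H(p)+H^*(\wt p)+2\int G\,dF_B+\tfrac12c^2=(\Psi_n+\Xi_n)-(\Psi_{n+1}+\Xi_{n+1}).$$
\end{lemma}

\begin{proof}
We have $\log\frac{1-\wt p}{1-p}=v_B-v_U$ and $\log\frac{\wt p}{p}=\varphi_B+v\circ T_B-v_U$. Therefore
$$H(p)+H^*(\wt p)=\int(v_B-v_U)\,dF_B+\int(\varphi_B+v\circ T_B-v_U)\,dF_C=\Psi_n-\Psi_{n+1}+\int\varphi_B\,dF_C .$$
Put $\Delta=d'-d$. By the chain rule and \eqref{rel},
\begin{equation}\label{crec}
(c_+',c_-')=(c_++c_-,\ c_-+2\Delta)\ \text{ (positive step)},\qquad (c_+',c_-')=(c_+,\ c_-+c_++2d')\ \text{ (negative step)}.
\end{equation}
In a positive step, $F_B$ and $F_C$ end at the values $d$ and $\Delta$. An integration by parts and \eqref{crec} give
$$\int\varphi_B\,dF_C=(c_++2d)\Delta-2\int G\,dF_B,\qquad \Xi_{n+1}-\Xi_n=-(c_++2d)\Delta-\tfrac12c_-^2 .$$
In a negative step they end at $-d$ and $-\Delta$, and
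$$\int\varphi_B\,dF_C=-c_-\Delta-2d^2-2\int G\,dF_B,\qquad \Xi_{n+1}-\Xi_n=c_-\Delta+2d^2-\tfrac12c_+^2 .$$
The lemma follows in both cases.
\end{proof}

\subsection{The reserve}
The term $\int G\,dF_B$ has no sign. We shall absorb it using the following functional.

Let $A$ and $X$ be positive functions on $[x_0,x_1]$ which satisfy \eqref{stack} in place of $B$ and $C$, with finitely many jumps. Let $\wt X\geq0$, and put $F_X(x)=\int_{x_0}^x(\wt X-X)$ and $g=A/X$. Define
$$\xi(X|A)=1+g\,(1-e^{-F_X}),\qquad \Res(X|A)=\int_{x_0}^{x_1}\big(\wt X\log\xi(X|A)-AF_X\big).$$

\begin{lemma}\label{reserve}
We have $\xi(X|A)(x)\geq1-\frac{g(x_0)}{1+g(x_0)}\exp(-\int_{x_0}^x\wt X)>0$. Moreover, with the convention $g(x_1^+)=0$,
\begin{equation}\label{reslow}
\Res(X|A)\geq K^{-1}\sum_z F_X(z)^2\log\frac{1+g(z^-)}{1+g(z^+)}\geq0,
\end{equation}
where $z$ runs over $x_1$ and the jumps of $g$, and $K$ depends only on a bound for $|F_X|$. Finally $\Res(X|A)\leq K'\sup F_X^2$, where $K'$ depends also on a bound for $g(x_0)$.
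\end{lemma}

\begin{proof}
The function $g$ decreases, and $\D g=-g(1+g)X$ away from its jumps. So $1+1/g(x)\geq(1+1/g(x_0))\exp(\int_{x_0}^xX)$, which gives the bound on $\xi$.

Let $\Lambda(g,F)=\int_0^F\log(1+g(1-e^{-t}))\,dt$. Then $\Lambda(0,F)=\Lambda(g,0)=0$, and
$$\partial_g\Lambda=\int_0^F\frac{1-e^{-t}}{1+g(1-e^{-t})}\,dt,\qquad g(1+g)\,\partial_g\Lambda=gF-\log\big(1+g(1-e^{-F})\big).$$
Away from the jumps, the derivative of $\Lambda(g,F_X)$ is therefore
$$(\wt X-X)\log\xi-X(gF_X-\log\xi)=\wt X\log\xi-AF_X .$$
Hence $\Res(X|A)=\sum_z\big[\Lambda(g(z^-),F_X(z))-\Lambda(g(z^+),F_X(z))\big]$. The integral formula shows that $\partial_g\Lambda\geq K^{-1}F^2/(1+g)$. It also shows that $\partial_g\Lambda=O(F^2)$ when $\xi$ is bounded below.
\end{proof}

We now choose $A$. For $x\in I_+^N$, let $j(x)$ be the negative step at which $x$ is removed from $I_+$, and let $j(x)=N'$ if $x\in I_+^{N'}$. In both cases $x$ lies in the image of the branch $T_-$ of stage $j(x)$. Let $\Gamma$ be the inverse of that branch, and put
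$$A=(W_-\circ\Gamma)\,\D\Gamma=-\eta_\Gamma/2 .$$
We call \emph{cut points} the discontinuities of $j(x)$.

The function $A$ jumps downwards at a cut point. Indeed, consider the cut point $m$ of a negative step. To its right $\Gamma=T_-^{-1}$. To its left $\Gamma=(T_+T_-)^{-1}$, which by \eqref{comm} has the same non-linearity at $m$ as $T_+^{-1}T_-^{-1}$. So $A(m^-)$ is the sum of $A(m^+)$ and of a positive term coming from $T_+$.

Between cut points, Lemma \ref{compose} applies after the change of variable $\Gamma$. Thus $(A,W_+)$ satisfies \eqref{stack} on $I_+^n$ at every stage $n$, and so does $(A+B,C)$ in every positive step. We put $\Res_n=\Res(W_+|A)$, computed on $I^n_+$.

\begin{lemma}\label{tilt}
In each step there is a function $\hat p$, with values in $(0,1)$, such that
$$H(p)+\int G\,dF_B=H(\hat p)+Q_n+\Res_n-\Res_{n+1},$$
where $Q_n=\Res(C|A+B)$ in a positive step and $Q_n=0$ in a negative step.
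\end{lemma}

\begin{proof}
In a positive step, write $\xi_B=\xi(B|A)$, $\xi_C=\xi(C|A+B)$ and $\xi_U=\xi(U|A)$. Expanding gives $Be^{-F_C}\xi_B+C\xi_C=U\xi_U$. We may therefore define $\hat p$ by
\begin{equation}\label{tiltplus}
1-\hat p=(1-p)\,e^{-F_C}\xi_B/\xi_U,\qquad \hat p=p\,\xi_C/\xi_U .
\end{equation}
Then
\begin{align*}
H(p)-H(\hat p)&=\int\big(\wt B\log\xi_B+\wt C\log\xi_C-\wt U\log\xi_U-\wt BF_C\big)\\
&=\Res(B|A)+\Res(C|A+B)-\Res(U|A)-\int F_C(\wt B-B).
\end{align*}
In a negative step, define
\begin{equation}\label{tiltminus}
1-\hat p=(1-p)e^{-G},\qquad\text{so that}\qquad \hat p=p\,\big(1+(B/C)(1-e^{-G})\big).
\end{equation}
On the removed interval, $T_-$ pulls back the densities $A$ and $W_+$ to $B$ and $C$. So the last factor is $\xi(W_+|A)\circ T_-$, which is positive, and
$$H(p)-H(\hat p)=\int\big(\wt C\log(\hat p/p)-BG\big)-\int G(\wt B-B)=\Res_n-\Res_{n+1}-\int G\,dF_B .\qedhere$$
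\end{proof}

Define the \emph{cost} of step $n$ to be $E_n=H(\hat p)+Q_n+\frac12c^2$, with $c$ as in Lemma \ref{step}. Its three terms are non-negative.

\begin{proposition}\label{budget}
We have $\sum_{N\leq n<N'}E_n\leq K(S_N^2+S_{N'}^2)$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{tilt} and its starred version; note that $\int G\,dF_B$ is unchanged when the orbits are exchanged. Insert both in Lemma \ref{step}, sum over $n$, and discard the non-negative starred entropies, the $Q_n^*$ and the reserves at stage $N$. This gives
$$\sum_{N\leq n<N'}E_n\leq(\Psi_N+\Xi_N)-(\Psi_{N'}+\Xi_{N'})+\Res_{N'}+\Res^*_{N'} .$$
At stage $N'$ the ratio $A/W_+$ is bounded. Also $F$ is monotone on each piece, by the choice of $h$, so that $|F|\leq S_{N'}$. Lemma \ref{reserve} then bounds the last two terms by $KS_{N'}^2$.
\end{proof}

\section{Hyperbolicity}\label{hyp}

\subsection{The cost controls the distance}

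\begin{proposition}\label{coercive}
There is $L$, depending only on $M$ and the sizes, such that $S_n^2\leq K\sum_{|j-n|\leq L}E_j$ whenever $N+L\leq n<N'-L$.
\end{proposition}

\begin{proof}
Let $\eps^2$ be the sum on the right. We consider steps within a bounded distance of $n$, and take $L$ large enough to cover all of them. Lengths are normalised so that $|I^n|=1$.

\vspace{1mm}
\noindent\emph{Positive steps.} Let $\mathcal{O}$ be the part of $I_+$ which is removed during the next $L_1$ steps. Fix $L_1$ so large that the interior of $\mathcal{O}$ contains all the breaks of $B$ and $C$, and the cut points of the next run of negative steps. Call \emph{singular} the right end of $I_+$ and the discontinuities of $A$, $B$, $C$ inside $\mathcal{O}$.

By bounded geometry, the singular points are boundedly many and uniformly separated, and so are their images under $h$. On $\mathcal{O}$ the functions $A,B,C$ are bounded above and below. So are $\xi_B$ and $\xi_U$, by Lemma \ref{reserve}. By Lemmas \ref{compose} and \ref{strict}, the ratio $(A+B)/C$ has a jump of definite size at each interior singular point. Hence \eqref{reslow}, applied to $Q_j\leq\eps^2$, gives
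\begin{equation}\label{FC}
F_C=O(\eps)\quad\text{at every singular point.}
\end{equation}

Put $\theta=e^{u_B-u_U}$, which is constant between the breaks of $B$ and $C$. By \eqref{tiltplus}, $(1-\wt p)/(1-\hat p)=\theta\xi_U/\xi_B$. If $\wt W_B,\wt W_U$ are the weights of the second orbit before and after the step, then
$$\frac{\theta\xi_U-\xi_B}{A}=\frac{\theta-1}{A}+\frac\theta U-\frac1B+e^{u_B}\Big(\frac1{\wt W_B}-\frac1{\wt W_U}\Big)\circ h .$$
By \eqref{ode}, $1/A$ has derivative $1$, and $1/B,1/U,1/\wt W_B,1/\wt W_U$ have derivative $-1$. So the right-hand side is constant between singular points. The bound $H(\hat p)\leq\eps^2$ and \eqref{pinsker} therefore give the pointwise estimate $\theta\xi_U=\xi_B+O(\eps)$ on $\mathcal{O}$.

At a singular point $z$, put $t=1-e^{-F_U(z)}$. Using \eqref{FC}, this estimate reads
\begin{equation}\label{theta}
\theta-1=At\,\big(1/B-\theta/U\big)+O(\eps)
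\end{equation}
for the limits from either side. Since $1/B-1/U$ is bounded below, \eqref{theta} shows that $\theta=1+O(\eps)$ on a given side of $z$ if and only if $t=O(\eps)$.

At a cut point, $A$ has a definite jump while $\theta,B,U$ are continuous. So $t(1/B-\theta/U)=O(\eps)$ there, and $\theta=1+O(\eps)$. Passing from one singular point to the next, we conclude that
\begin{equation}\label{usame}
u_U=u_B+O(\eps)
\end{equation}
on all of $I_+$, and that $F_B,F_U=O(\eps)$ at every singular point. The singular points include the right end and the next cut points. Hence $d=O(\eps)$ at every stage, including those in negative runs.

\vspace{1mm}
\noindent\emph{Negative steps.} By \eqref{tiltminus}, the ratio $(1-\wt p)/(1-\hat p)=e^{u_B-u_U+d'}$ is constant on each piece. So \eqref{pinsker} gives \eqref{usame} for these steps too.

\vspace{1mm}
\noindent\emph{Conclusion.} The cost gives $c_-=O(\eps)$ in positive steps and $c_+=O(\eps)$ in negative steps. By \eqref{crec}, both are $O(\eps)$ at every stage.

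When a break is in the upper branch, $u_B$ is continuous there, so by \eqref{usame} the jump of $u_U$ is $O(\eps)$. In later steps this jump changes by $O(\eps)$. By Lemma \ref{strict}, the oscillation of $u$ on each of $I_+$ and $I_-$ is $O(\eps)$.

In any step, additivity of the weights of the second orbit gives $e^{v_U}U=e^{v_B}B+e^{\varphi_B+v\circ T_B}C$. By what precedes, this becomes
$$U=e^{-F_C}B+e^{u\circ T_B-u_B}\,e^{F_B}C+O(\eps).$$
At the left end $F_B=F_C=0$, so $u\circ T_B=u_B+O(\eps)$. Hence $\operatorname{osc}_Iu=O(\eps)$, and at every point
$$1-e^{-F_C}=(C/B)(e^{F_B}-1)+O(\eps).$$
At a break of $B$ or $C$, the ratio $C/B$ has a definite jump while $F_B$ and $F_C$ are continuous. So both are $O(\eps)$ there. Every break takes part in one of any $L_0$ consecutive steps, and in the other steps $F(y_i)$ changes by at most $|d'-d|$. Thus $S_n=O(\eps)$.
\end{proof}

\subsection{Proof of the first part of Theorem \ref{main}}
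Propositions \ref{budget} and \ref{coercive} give
\begin{equation}\label{flare}
\sum_{N+L\leq n<N'-L}\dist(P_n,\wt P_n)^2\leq K\big(\dist(P_N,\wt P_N)^2+\dist(P_{N'},\wt P_{N'})^2\big).
\end{equation}

\noindent\emph{Uniqueness.} Suppose that two elements of $\K_M$ have the same itinerary. The right-hand side of \eqref{flare} is bounded, so the series $\sum_{n\in\mathbb{Z}}\dist(P_n,\wt P_n)^2$ converges. The right-hand side therefore tends to $0$ as $N\to-\infty$ and $N'\to+\infty$. Hence the two orbits coincide.

\vspace{1mm}
\noindent\emph{Hyperbolicity.} Let $(\zeta_n)$ be an orbit of $\D\Rn$ above an element of $\K_M$. Apply \eqref{flare} to perturbations tangent to $\zeta_N$ and let their size tend to $0$. Consecutive norms $|\zeta_n|$ are comparable, so we obtain, for all $N<N'$,
\begin{equation}\label{linear}
\sum_{N\leq n\leq N'}|\zeta_n|^2\leq K\big(|\zeta_N|^2+|\zeta_{N'}|^2\big).
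\end{equation}
The sums $\Sigma_r=\sum_{|j|\leq r}|\zeta_{n+j}|^2$ thus satisfy $\Sigma_{r-1}\leq(1-1/K)\Sigma_r$. It follows that, for a suitable fixed $r$,
\begin{equation}\label{quarter}
|\zeta_n|\leq\tfrac14\max(|\zeta_{n-r}|,|\zeta_{n+r}|).
\end{equation}

Let $E^s$ be the space of vectors with bounded forward orbit, and $E^u$ the space of vectors with bounded backward orbit. By \eqref{quarter}, $E^s\cap E^u=0$, and orbits in $E^s$ tend to $0$. Then \eqref{linear} gives $\sum_{n\geq N}|\zeta_n|^2\leq K|\zeta_N|^2$ on $E^s$, which is uniform exponential contraction. The same holds for $E^u$ in negative time.

Since $\D\Rn^n$ is symplectic, there is a $k$-dimensional subspace on which $|\zeta_n|\leq K|\zeta_0|$. By \eqref{linear}, the intermediate vectors satisfy a similar bound. A limit of such subspaces as $n\to\infty$ lies in $E^s$, so $\dim E^s\geq k$. Likewise $\dim E^u\geq k$. Therefore $\K_M$ is uniformly hyperbolic, with $\dim E^s=\dim E^u=k$. Together with Proposition \ref{limits}, this proves the first part of Theorem \ref{main}. \qed

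\section{Rigidity}\label{rigidity}

We now prove the second part of Theorem \ref{main}.

\subsection{Convergence of renormalisations}
Let $P_n,\wt P_n\in\E$ be associated with $f$ and $\wt f$ by Theorem \ref{GKthm}, and let $\delta_n=\dist(P_n,\wt P_n)$. By Proposition \ref{limits}, limits of the two sequences along common times are elements of some $\K_M$ with the same itinerary. So they are equal, and $\delta_n\to0$.

Measure $\delta_n$ with the norm used in \eqref{quarter}. That inequality persists near $\K_M$, and both sequences are orbits up to errors $O(\lambda^n)$. For large $n$ we get
$$\delta_n\leq\tfrac12\max(\delta_{n-r},\delta_{n+r})+O(\lambda^n).$$
Hence $\sup_{j\geq n}\delta_j$ decays exponentially, and $\dist(\Rn^nf,\Rn^n\wt f)=O(\theta^n)$ for some $\theta<1$.

\subsection{Regularity of the conjugacy}
The remaining argument is standard; compare \cite{dFdM,Gh}. Let $h$ be the conjugacy with $h(0)=0$. The function $\varphi=\log\D\wt f\circ h-\log\D f$ is continuous. Let $\varphi_n$ be its Birkhoff sum up to the first return to $I^n$.

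The endpoints of the atoms of stage $n+j$ in $I^n$ are obtained by applying $O(j)$ branches of the stages $n,\dots,n+j$. After rescaling, $h$ therefore moves them by $O(K^j\theta^n)$. These atoms have exponentially small relative length in $j$. Taking $j$ to be a small multiple of $n$ shows that the rescaling of $h$ on $I^n$ is exponentially close to the identity. Since $h$ maps pieces to pieces, $\sup|\varphi_n|=O(\theta_1^n)$ for some $\theta_1<1$.

Any Birkhoff sum of $\varphi$ starting at $0$ splits into boundedly many terms $\varphi_n$ for each $n$, so these sums are bounded. By the Gottschalk--Hedlund theorem, $\varphi=w\circ f-w$ with $w$ continuous. The atoms at a point $x$ have lengths comparable to $1/\sum_{j<q_n}\D f^j(x)$, and similarly for $\wt f$. So $h$ is bi-Lipschitz. The function $\log\D h-w$ is then $f$-invariant, hence constant by ergodicity, and $h$ is $\mathcal{C}^1$.

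The same splitting shows that the oscillation of $w$ on $I^n$ is $O(\theta_1^n)$. To pass to another atom of stage $n$, one adds boundedly many terms $\varphi_j$ for each $j\leq n$. Each is evaluated on an interval whose relative length in $I^j$ is exponentially small in $n-j$. Its oscillation is thus $O(\min(\theta_1^j,\lambda_1^{n-j}))$ for some $\lambda_1<1$. So $w$ has exponentially small oscillation on all atoms of stage $n$. These atoms have length at least $K^{-n}$, and hence $w$ is H\"older. \qed

\section{An elliptic periodic point}\label{ell}

Let $g$ and $f_0$ be as in Theorem \ref{elliptic}, and let $\gamma=(1+\sqrt5)/2$. The steps of $g$ eventually alternate in sign. By Theorem \ref{main} with $k=1$, the renormalisations of $g$ converge to a hyperbolic orbit of period two.

The branches of $\Rn^nf_0$ are bounded compositions of branches of renormalisations of $g$, following an eventually periodic pattern. So $\Rn^nf_0$ converges to the orbit of a periodic point $P\in\E$. Since $\alpha=[3,4,4,\dots]$, the period is eight.

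\subsection{Cross-ratio coordinates}
Put $w_n=((-\gamma)^{-n},\gamma^n)$, so that $w_{n+2}=w_{n+1}+w_n$. These vectors generate a lattice $\Omega\subset\mathbb{R}^2$. By suspension, the periodic orbit with one break defines a transverse projective structure for the vertical foliation of $\mathbb{R}^2\setminus\Omega$. This structure is invariant under $\Omega$ and under the linear map $w_n\mapsto w_{n+2}$.

The point $P$ is the same structure on $\mathbb{R}^2/\Omega'$, where $\Omega'$ has index two in $\Omega$. After shifting indices, $w_n\in\Omega'$ exactly when $3$ divides $n$. The change of marking which corresponds to $\Rn^8$ is $w_n\mapsto w_{n+6}$.

We use the cross-ratio coordinates of \cite{FG}. Take a triangulation with vertices at the marked points. An edge is the diagonal $x_1x_3$ of a positively oriented quadrilateral, whose vertices develop to points $x_1,\dots,x_4$ of the projective line. Its coordinate is
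$$X=\frac{(x_1-x_2)(x_3-x_4)}{(x_2-x_3)(x_1-x_4)} .$$
When these numbers are finite and non-zero, they are local coordinates on the space of holonomies with a chosen fixed point at each marked point. Their product around a marked point is $e^{\pm s}$. Flipping an edge inverts its coordinate $X$, multiplies two opposite sides of the quadrilateral by $1+X$, and multiplies the other two by $(1+X^{-1})^{-1}$. The orientation decides which pair of sides gets which factor.

At time $n$, use the triangulation by the translates of $w_n,w_{n+1},w_{n+2}$. An edge $w_n$ is the diagonal of a parallelogram with sides $w_{n+1},w_{n+2}$. Flipping all these edges produces the edges $w_{n+3}$ and the triangulation of time $n+1$. Let $Y_n(x)$ be the coordinate, just before it is flipped, of the edge $w_n$ with midpoint $x$.

The orientation of $(w_{n+1},w_{n+2})$ alternates with $n$. Following a new edge $w_{n+3}$ through the next two flips gives
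\begin{equation}\label{Ysystem}
Y_{n+3}(x)\,Y_n(x)=\prod_\pm\psi_n\big(Y_{n+1}(x\pm\tfrac12w_{n+2})\big)\,\psi_n\big(Y_{n+2}(x\pm\tfrac12w_{n+4})\big).
\end{equation}
Here $\psi_n(Y)=1+Y$ for one parity of $n$, which we may take to be even, and $\psi_n(Y)=(1+Y^{-1})^{-1}$ for the other.

At $P$ we have $Y_n\equiv a$ for even $n$ and $Y_n\equiv b$ for odd $n$. The vertices of each parallelogram lie on the boundary of a rectangle, with horizontal and vertical sides, which has no marked point in its interior. So their developed images are ordered like their abscissae. The abscissae themselves give the cross-ratios $-\gamma^2$ and $-\gamma^{-2}$, alternately. Hence $a$ and $b$ are negative and lie on opposite sides of $-1$. Equation \eqref{Ysystem} becomes
\begin{equation}\label{ab}
ab=t^2,\qquad t:=(1+a)(1+b)<0 .
\end{equation}

At an even time, the three coordinates are $a$, $b/(1+a)^2$ and $1/b$, and each occurs twice around a marked point. So $\Pi=-a/(1+a)^2$ equals $e^{\pm s/2}$. By \eqref{ab}, $\Pi^{-1}=-b/(1+b)^2$ and $a+b=t-1-t^2$. Put $\tau=-(t+t^{-1})\geq2$. Then
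\begin{equation}\label{tau}
2\cosh(s/2)=\Pi+\Pi^{-1}=-(a+b)(1+t^{-2})-4=\tau^2+\tau-4 .
\end{equation}

\subsection{Proof of the first part of Theorem \ref{elliptic}}
The tangent space at $P$ splits into an even and an odd part under the deck transformation. The even part is the tangent space of the problem with one break, and is hyperbolic.

Let $\chi$ be the linear form with $\chi(w_n)=\pi\mathsf{F}_n$, where $\mathsf{F}_n$ is the Fibonacci sequence. Complexified odd variations have the form $\delta\log Y_n(x)=e_n\,e^{i\chi(x)}$. The Fibonacci sequence modulo $4$ is $0,1,1,2,3,1$, with period six. So $e^{i\chi}$ is invariant on $\frac12\Omega$ under $w_n\mapsto w_{n+6}$. The numbers $\omega_n=\cos(\chi(w_n)/2)$ equal $(-1)^{n/3}$ if $3$ divides $n$, and vanish otherwise. Linearising \eqref{Ysystem} gives
$$e_{n+3}+e_n=\begin{cases}\dfrac{2b}{1+b}\,\omega_{n+2}\,e_{n+1}+\dfrac{2a}{1+a}\,\omega_{n+4}\,e_{n+2},& n\text{ even},\\[3mm] \dfrac{2}{1+a}\,\omega_{n+2}\,e_{n+1}+\dfrac{2}{1+b}\,\omega_{n+4}\,e_{n+2},& n\text{ odd}.\end{cases}$$
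The variables $e_{3j}$ decouple. They measure the difference between the two sizes, and vanish on vectors tangent to $\E$. The others satisfy
$$e_4=-e_1+p\,e_2,\qquad e_5=-e_2+q\,e_4,\qquad e_7=-e_4+p'e_5,\qquad e_8=-e_5+q'e_7,$$
where
$$p=\frac{-2}{1+a},\qquad q=\frac{2a}{1+a},\qquad p'=\frac{2b}{1+b},\qquad q'=\frac{-2}{1+b}.$$
Thus $pq=4\Pi$, $p'q'=4/\Pi$, $p'q=4t$ and $pq'=4/t$. The map $(e_1,e_2)\mapsto(e_7,e_8)$ has determinant one. By \eqref{tau}, its trace is
$$1-p'q-pq'+(pq-1)(p'q'-1)=18+4\tau-4(\Pi+\Pi^{-1})=34-4\tau^2 .$$
As a check, $s=0$ gives $\tau=2$ and the trace $18=\gamma^6+\gamma^{-6}$ predicted by the linear theory.

The trace lies in $(-2,2)$ exactly when $2\sqrt2<\tau<3$. By \eqref{tau} this means $4+2\sqrt2<2\cosh(s/2)<8$, that is, $11+8\sqrt2<\cosh s<31$. \qed

\begin{remark}\label{genus}
A cyclic cover of $\mathbb{R}^2/\Omega'$ of degree $n$, totally branched over the two marked points, has genus $n$. A power of the change of marking lifts to it, and pulling back projective structures is an equivariant immersion. Hence the renormalisation of piecewise Moebius GIETs, with fixed holonomy at the singularities, has non-hyperbolic periodic points in every genus.
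\end{remark}

\section{Locking of the invariant measure}\label{lock}

Let $\mathcal{F}=\Rn^8$ near $P$, and let $s$ be in the elliptic range. Then $P$ has one stable, one unstable and two central multipliers $e^{\pm i\vartheta}$. Here $2\cos\vartheta=34-4\tau^2$, so $\vartheta$ is a strictly monotone analytic function of $s$. For every $l$ there is a local centre manifold of class $\mathcal{C}^l$ \cite{HPS}. It is a symplectic surface, and we denote by $\mathcal{F}_c$ the restriction of $\mathcal{F}$ to it.

\subsection{An island of stability}

\begin{lemma}\label{island}
For some $s$ in the elliptic range, $P$ has arbitrarily small $\mathcal{F}_c$-invariant neighbourhoods in the centre manifold.
\end{lemma}

\begin{proof}
Let $s_0$ be the parameter with $\vartheta=2\pi/5$, and put $\epsilon=\vartheta-2\pi/5$. We use the resonant normal form \cite{Ta}. In formal symplectic coordinates $z$, whose coefficients are analytic in $\epsilon$, the map $\mathcal{F}_c$ is the rotation by $2\pi/5$ composed with the time-one map of a formal Hamiltonian
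$$\mathcal{H}_\epsilon=\tfrac12\epsilon|z|^2+O(|z|^3)$$
which is invariant under this rotation.

Suppose first that $\mathcal{H}_0=0$. In the analytic equation $\mathcal{F}^5(x)=x$ at $s=s_0$, solve for the two hyperbolic coordinates by the implicit function theorem. The two remaining equations vanish formally, hence identically. So there is a disc of fixed points of $\mathcal{F}^5$ through $P$. It lies in the centre manifold, and the lemma holds for $s_0$.

Otherwise, let $r^m\kappa(\theta)$, in polar coordinates, be the lowest non-zero homogeneous term of $\mathcal{H}_0$; here $m\geq3$. Rescale $z$ by $\epsilon^{1/(m-2)}$ and normalise the quadratic part. As $\epsilon\to0^+$, the Hamiltonian converges coefficientwise to $\frac12r^2+r^m\kappa(\theta)$. For this limit, the area enclosed by the level curve of small energy $E$ is
$$2\pi E-(2E)^{m/2}\int\kappa+m(2E)^{m-1}\int\kappa^2+o(E^{m-1}).$$
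This is not linear in $E$, so one of the Birkhoff coefficients of the limit is non-zero. The same then holds for $\mathcal{H}_\epsilon$ with $\epsilon>0$ small, and for $\mathcal{F}_c$ if moreover $\vartheta/2\pi$ is irrational. By Moser's twist theorem \cite{Mo}, which requires only finitely many derivatives, $P$ is surrounded by arbitrarily small invariant curves.
\end{proof}

\subsection{Proof of the second part of Theorem \ref{elliptic}}
Fix $s$ as in Lemma \ref{island}.

We first observe that no point $Q\neq P$ of the local unstable curve has the rotation number of $P$. This curve is the pull-back of the unstable curve of the problem with one break. If $Q$ had the rotation number of $P$, the pair with one break below $Q$ would have a complete orbit with alternating itinerary. That orbit is convex, and has bounded derivatives by Denjoy's inequality, so it belongs to some $\K_M$. By uniqueness it is the periodic orbit, and $Q=P$.

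By \cite{HPS}, there are $\mathcal{C}^1$-coordinates $(x_s,x_u,z)$ on a small neighbourhood $\mathcal{N}$ of $P$ with the following properties. The centre-unstable manifold is $\{x_s=0\}$, and on it $z$ is constant along the strong unstable leaves. Thus $\mathcal{F}$ acts by
$$|x_s'|\leq\theta_0|x_s|,\qquad z'=\mathcal{F}_c(z)+O(|x_s|),$$
with $\theta_0<1$. Let $\lambda$ be given by Theorem \ref{GKthm} for maps near $f_0$, and fix $\theta$ with $\max(\theta_0,\lambda^8)<\theta<1$. The linear part of $\mathcal{F}_c$ is a rotation. After shrinking $\mathcal{N}$, we may therefore extend $\mathcal{F}_c$ to a homeomorphism of the plane whose inverse has a Lipschitz constant $K_0<1/\theta$.

Let $\eps>0$. Choose $n_0$ large and in the phase of $P$, and then $f$ very close to $f_0$. By Theorem \ref{GKthm}, the pairs $\Rn^{n_0+8j}f$ are $\eps\theta^j$-close to points $x^j\in\E$ such that
$$\dist(x^0,P)\leq\eps,\qquad \dist(\mathcal{F}x^j,x^{j+1})\leq\eps\theta^j,$$
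for as long as these points remain in $\mathcal{N}$. During that time $|x_s^j|=O(\eps\theta^j)$, and so $z^{j+1}=\mathcal{F}_c(z^j)+O(\eps\theta^j)$. Consequently
$$\big|\mathcal{F}_c^{-j-1}(z^{j+1})-\mathcal{F}_c^{-j}(z^j)\big|=O\big(\eps(K_0\theta)^j\big),$$
and $\mathcal{F}_c^{-j}(z^j)=O(\eps)$. By Lemma \ref{island}, the $z^j$ remain as small as we wish when $\eps$ is small.

Now assume that $f$ has rotation number $\alpha$, and suppose that the sequence $x^j$ leaves $\mathcal{N}$. It does so with $x_s$ and $z$ small. It is then close to a fixed compact part of the unstable curve which does not contain $P$. By our first observation and the continuity of the rotation number, the corresponding renormalisation of $f$ does not have the rotation number of $P$. This contradicts the assumption on $f$.

So the sequence remains in $\mathcal{N}$ for ever. Then $f$ has the same itinerary as $f_0$, hence the same combinatorics, and $\mu[b_0,b_1]=1/2$. \qed

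\end{document}
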